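# Turaev–Viro sums detect taut and product sutured manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the lowest order term of the Turaev–Viro sum, at a generic parameter, of an irreducible atoroidal sutured 3-manifold with no second homology mod 2. Its exponent is the least complexity of a surface spanning the sutures, and its coefficient is the number of such surfaces up to isotopy. For a handlebody, the sum reduces to a Kauffman bracket in a connected sum of copies of $S^1\times S^2$. This bracket therefore decides whether a free Seifert surface has minimal genus, and whether it is a fiber.

**Contents.** 1. Introduction. 2. Triangulations. 3. The state sum. 4. Skein modules. 5. Normal surfaces in an isotopy class. 6. The lowest order term. Appendix A. Proof of Proposition 4.1.

## 1. Introduction

### 1.1. Quantum invariants and the genus

Cutting a knot exterior along a Seifert surface produces a sutured manifold. The surface has minimal genus exactly when this manifold is taut [Ga], and it is a fiber exactly when this manifold is a product. Sutured Floer homology detects both properties [Ju]. An old problem of quantum topology is to find the genus and fiberedness in the invariants built from the Kauffman bracket.

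The colored Jones polynomials of the knot itself do not determine the genus, as the Conway and Kinoshita–Terasaka knots show. The positive results known to us apply to special knots or give one implication only.

- Futer–Kalfagianni–Purcell [FKP] and Futer [Fu] showed that a coefficient of the Jones polynomial decides whether the state surface of an adequate diagram is a fiber.
- López-Neumann–van der Veen [LV] and Orland et al. [OSSS] studied the leading terms of non-semisimple invariants and of the Gukov–Manolescu series for fibered knots.
- Carrega–Martelli [CM] bounded the ribbon genus of a link in $\#^g(S^1\times S^2)$ using the order of its bracket at $A^2=i$.

The work closest to ours is that of Frohman and Kania-Bartoszynska [FK]. They wrote the Turaev–Viro sum at a generic parameter as a sum over surfaces, and bounded each term using the Euler characteristic of its surface. Garoufalidis–Hodgson–Hoffman–Rubinstein [GHHR] obtained a similar description of the 3D-index.

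These results bound the order of the sum from below, but they do not determine it. The same isotopy class appears many times and with both signs: a normal representative counts $+1$, while a representative with one octagon counts $-1$. We prove that the signs of each isotopy class of least complexity add up to exactly $1$.

### 1.2. Preliminaries

Throughout, $Y$ is a compact, connected, oriented 3-manifold, and $\gamma\subset\partial Y$ is a nonempty multicurve that divides $\partial Y$ into subsurfaces $R_+$ and $R_-$ with $\partial R_\pm=\gamma$. We assume that

$$Y\text{ is irreducible, contains no incompressible torus, and }H_2(Y;\mathbb Z/2)=0.\tag{1}$$

In particular $\partial Y$ is connected. Every handlebody satisfies (1), and so does the exterior of an incompressible Seifert surface of a hyperbolic knot.

A *spanning surface* is a properly embedded surface with boundary $\gamma$ and without closed components. Put
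$$x(Y,\gamma)=\min\{-\chi(F): F\text{ a spanning surface}\}.$$
A spanning surface attaining the minimum is called *minimal*. Let $N(Y,\gamma)$ be the number of minimal surfaces up to isotopy rel boundary.

We write $\mathcal S(M)$ for the Kauffman bracket skein module over $\mathbb Q(A)$. If $H$ is a handlebody, its double $DH$ is a connected sum of copies of $S^1\times S^2$, and $\mathcal S(DH)$ is one-dimensional and spanned by the empty link [HP, Pr2]. This defines the bracket $\langle L\rangle_{DH}\in\mathbb Q(A)$ of a framed link, normalized by $\langle\emptyset\rangle=1$. Curves on $\partial H$ carry the surface framing.

We expand all rational functions at $A=0$, write $\operatorname{ord}$ for the order in $A$, and set
$$u=-A^2 .$$

### 1.3. Our results

**Theorem 1.1.** *For a handlebody $H$ with sutures $\gamma$,*
$$\langle\gamma\rangle_{DH}=N(H,\gamma)\,u^{x(H,\gamma)}+\text{terms of higher order}.$$

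The bracket specializes to the normalized $SU(2)$ Witten–Reshetikhin–Turaev invariants of $\gamma\subset DH$ at large levels [Co]. These invariants therefore determine $x$ and $N$.

For general $Y$, the bracket is replaced by the Turaev–Viro sum $Z(Y,\gamma)$ of an efficient triangulation, defined in Sections 2 and 3.

**Theorem 1.2.** *Every $(Y,\gamma)$ satisfying (1) has an efficient triangulation. For any such triangulation, the Turaev–Viro sum converges in $\mathbb Q(\!(A)\!)$, the number $N(Y,\gamma)$ is finite, and*
$$Z(Y,\gamma)=N(Y,\gamma)\,u^{x(Y,\gamma)}+\text{terms of higher order}.$$

**Corollary 1.3.** *Suppose that $\chi(R_+)=\chi(R_-)=-r$.*

*(a) $(Y,\gamma)$ is taut if and only if $\operatorname{ord}Z(Y,\gamma)=2r$.*

*(b) $(Y,\gamma)$ is a product if and only if the lowest order term of $Z(Y,\gamma)$ is $u^{r}$.*

Recall that a Seifert surface is *free* if its exterior is a handlebody. Seifert's algorithm produces such a surface from any knot diagram.

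**Corollary 1.4.** *Let $S$ be a Seifert surface of genus $g$ for a knot $K\subset S^3$, and let $Y$ be its exterior, with suture $K$.*

*(a) Suppose that $S$ is free. Then $S$ has minimal genus if and only if $\operatorname{ord}\langle K\rangle_{DY}=4g-2$. It is a fiber if and only if $\langle K\rangle_{DY}=(-A^2-A^{-2})^{1-2g}$.*

*(b) Suppose that $K$ is hyperbolic and $S$ is incompressible. Let $Y_m$ be the union of $m$ consecutive lifts of $Y$ to the infinite cyclic cover, with a longitude as suture. Then $\operatorname{ord}Z(Y_m,K)=4g(K)-2$ for all large $m$.*

The proof has an algebraic half and a topological half.

- The state sum is a linear functional on the skein module. For a product region, it descends to the one-dimensional skein module of the double. This forces the signed count of surfaces between two parallel normal surfaces to be $1$.
- Möbius inversion then identifies the signed count in an isotopy class with the Euler characteristic of a finite poset of normal surfaces. A cut-and-paste argument shows that this Euler characteristic is $1$.

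For cusped manifolds, an analogous functional was constructed by Garoufalidis–Yu [GY2]. Our poset is a normal surface analogue of the Kakimizu complex, whose contractibility is due to Przytycki–Schultens [PS]. Theorem 1.1 may also be compared with the formula of Magee–Puder [MP] for word measures on unitary groups, and with the non-cancellation theorem of Brannan–Collins [BC] for the Temperley–Lieb algebra.

### 1.4. Further directions

The homological condition in (1) serves to exclude one-sided surfaces and closed components. We do not treat those cases. When $Y$ is not a handlebody, we show that the lowest order term of $Z(Y,\gamma)$ is independent of the triangulation, but we make no claim about the higher terms.

## 2. Triangulations

### 2.1. Weights and surfaces

Our triangulations need not be simplicial. We require that all vertices lie on $\partial Y$, and that $\gamma$ be a normal curve meeting each boundary edge at most once. The 1-skeleton is denoted by $\Gamma$.

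A *weight* $n$ assigns a nonnegative integer to each edge, so that the three numbers around each face have even sum and satisfy the triangle inequalities. It determines normal arcs in the faces. Capping the resulting curves with discs in the tetrahedra gives an embedded surface $F_n$, called *spinal* in [FK]. A disjoint union of spinal surfaces is spinal, and so is each component of a spinal surface.

In a tetrahedron $T$, the six numbers $n_e$ are uniquely those of $t_1,\dots,t_4$ normal triangles and $p_1,p_2,p_3$ normal quadrilaterals, with $\min_j p_j=0$. Define
$$D_T=\sum t_i+\sum p_j,\qquad \delta_T=p_1p_2+p_2p_3+p_3p_1,\qquad \delta(n)=\sum_T\delta_T,$$
$$\chi(n)=\#\{\text{points on edges}\}-\#\{\text{arcs in faces}\}+\sum_T D_T,\qquad d(n)=-\chi(n)+\delta(n).$$
The surface $F_n$ is normal exactly when $\delta(n)=0$.

Suppose that two of the $p_j$, say $p$ and $p'$, are nonzero. Then $F_n\cap T$ consists of the triangles and of $\gcd(p,p')$ parallel *long discs* [FK, GHHR]. Summing over such tetrahedra gives
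$$d(n)=-\chi(F_n)+\sum\big((p-1)(p'-1)+\gcd(p,p')-1\big)\ \ge\ -\chi(F_n).\tag{2}$$
We call $F_n$ *tight* if equality holds, and we define its sign by $\epsilon(F_n)=(-1)^{\delta(n)}$. A tight surface has at most one long disc in each tetrahedron. These discs are the helicoids of Bachman [Ba].

We need two properties of a long disc.

1. Any other disc of a spinal surface in the same tetrahedron is a triangle or is parallel to it.
2. On each of its sides there is an edge segment with both ends on the long disc, and hence a bigon between the long disc and that edge. The bigon can be chosen to miss the triangles.

For the second property, note that the boundary of the long disc has at least eight points on the edges, and has two vertices of $T$ on each side. Only six of the edge segments on a given side can end at a vertex.

### 2.2. Efficient triangulations

We call a triangulation *efficient* if every nonempty closed spinal surface has negative Euler characteristic.

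**Proposition 2.1.** *Every $(Y,\gamma)$ satisfying (1) has an efficient triangulation.*

*Proof.* We first cut $Y$ into balls along disc faces, with all vertices on $\partial Y$. If $Y$ is a handlebody, use a system of meridian discs.

Otherwise $\partial Y$ has genus at least two. By [CCHS], $Y$ has a geometrically finite hyperbolic structure in which a pants decomposition of $\partial Y$ is parabolic. The convex core has totally geodesic boundary, and its double has finite volume. Decompose the double into convex ideal polyhedra [EP], cut along the boundary of the core, and truncate the cusps. This cuts $Y$ into balls as required.

Next, triangulate $\partial Y$ finely, so that the trace of the decomposition is a subcomplex and $\gamma$ meets each edge at most once. Triangulate the interior faces without new vertices. Finally, cone each ball from a vertex in the interior of one of its faces on $\partial Y$.

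Let $F$ be a closed spinal surface. It meets each interior face of the decomposition in arcs joining distinct sides. No component of $F$ lies inside a ball, since such a component would cross all edges at the cone vertex, including those on $\partial Y$. In the handlebody case it follows that $F$ is empty.

In the other case, replace the pieces of $F$ in the balls by discs with the same boundary curves. This gives a surface $F'$ with $\chi(F)\le\chi(F')$. Each of these curves is a closed non-backtracking path in the dual graph of an ideal polyhedron. By Rivin's inequalities [Ri], the exterior angles along it add up to at least $2\pi$, with equality only for a vertex link.

The Gauss–Bonnet formula now gives $\chi(F')<0$, unless all the curves are vertex links. In that event $F'$ would contain a cusp torus of the double. This is impossible, because every cusp torus crosses the boundary of the core. $\square$

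From now on we fix an efficient triangulation.

## 3. The state sum

### 3.1. The terms

We use the evaluations $\Delta_k=(-1)^k[k+1]$, $\theta$ and $\operatorname{Tet}$ of the colored circle, theta graph and tetrahedral graph [KL], where $[k]=(A^{2k}-A^{-2k})/(A^2-A^{-2})$. For a weight $n$, let
$$z(n)=\prod_e\Delta_{n_e}\ \prod_f\theta_f^{-1}\ \prod_T\operatorname{Tet}_T ,\tag{3}$$
where $e$ and $f$ run over the interior edges and faces. The Turaev–Viro sum is
$$Z(Y,\gamma)=\sum_n z(n),$$
taken over the weights with $n_e=|\gamma\cap e|$ on the boundary edges. We define $Z(Y,\emptyset)$ in the same way.

The next lemma is the estimate of [FK], with the sign recorded.

**Lemma 3.1.** $z(n)=(-1)^{\delta(n)}\,u^{d(n)}\,(1+O(A^4))$.

*Proof.* We have $[k]!=A^{-k(k-1)}(1+O(A^4))$. Up to factors $1+O(A^4)$, this gives $\Delta_k=u^{-k}$ and $\theta_f=u^{-a_f}$, where $a_f$ is the number of arcs in $f$.

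In the alternating sum for $\operatorname{Tet}_T$ [KL], the orders of the summands strictly decrease as the index increases. The last summand is
$$(-1)^{D_T}\frac{[D_T+1]!\ \prod_{i,j}[t_i+p_j]!}{\prod_i[t_i]!\ \prod_j[p_j]!\ \prod_{e\subset T}[n_e]!}=u^{-D_T}A^{2\delta_T}(1+O(A^4)).$$
Multiply these factors, and note that $\partial Y$ carries equally many points and arcs. $\square$

### 3.2. Regions between normal surfaces

Let $G_-$ and $G_+$ be disjoint normal surfaces whose boundaries are parallel copies of $\gamma$, one on each side of $\gamma$. Suppose that they cobound a region $P$ that meets $\partial Y$ in an annular neighborhood of $\gamma$.

The region $P$ contains no vertex, and the triangulation cuts it into balls. A piece of a tetrahedron contains at most one segment of each edge and at most one piece of each face. We regard it as a tetrahedron whose missing edges have weight $0$.

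Assigning weights to the edge segments in $P$, we define $Z(P,\gamma)$ and $Z(P,\emptyset)$ by (3). These weights correspond bijectively to the spinal surfaces of $Y$ that lie between $G_-$ and $G_+$. The correspondence preserves $d$ and $\delta$, and Lemma 3.1 continues to hold. Closed spinal surfaces in $P$ have negative Euler characteristic, because they are spinal in $Y$.

## 4. Skein modules

In this section $M$ is either $Y$ or a region $P$ as above.

### 4.1. The state sum as a functional

Truncate the vertices of $M$ and drill out the interior edges. The result is a handlebody $H$, possibly disconnected, which the interior faces cut into balls. We recover $M$ by attaching 2-handles along the meridians $B_e\subset\partial H$ of the edges.

Let $B^{(n)}$ be the link $B=\bigcup B_e$ with each $B_e$ colored by the Jones–Wenzl projector of size $n_e$, and put $\Delta(n)=\prod_e\Delta_{n_e}$. Cutting $DH$ along the doubles of the faces gives, as in [Ro],
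$$z(n)=\Delta(n)\,\langle\gamma\cup B^{(n)}\rangle_{DH}.$$

**Proposition 4.1.** *For a framed link $L$ in the interior of $H$, the series*
$$Z(L)=\sum_n\Delta(n)\,\langle L\cup B^{(n)}\rangle_{DH}$$
*converges in $\mathbb Q(\!(A)\!)$ and defines a linear functional on $\mathcal S(M)$. The same holds for links in the other half $\overline H$ of $DH$, with $M$ replaced by its mirror image $\overline M$.*

The proof is in Appendix A. Taking $L=\gamma$ shows that $Z(M,\gamma)$ converges. By (2) and efficiency,
$$Z(M,\emptyset)=1+O(A).\tag{4}$$

### 4.2. Handlebodies

**Proposition 4.2.** *If $M$ is a disjoint union of handlebodies, then*
$$Z(M,\gamma)=Z(M,\emptyset)\,\langle\gamma\rangle_{DM}.$$

*Proof.* The surface $\Sigma^\circ=\partial M\cap\partial H$ is $\partial M$ with some discs removed, and it is disjoint from $B$. A link in $\Sigma^\circ\times[-1,1]\subset DH$ can be pushed into either half of $DH$ without meeting $B$. Hence the two functionals of Proposition 4.1 agree on the skein algebra of $\Sigma^\circ$.

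That algebra surjects onto the skein algebra $\mathcal S(\partial M)$. We obtain a functional on $\mathcal S(\partial M)$ that factors through both $\mathcal S(M)$ and $\mathcal S(\overline M)$.

The skein module of a manifold with a Heegaard surface is the quotient of the skein algebra of that surface by the handle slides on its two sides; see [Pr1, Proposition 2.2] and [GY1, Proposition 1.2]. So our functional factors through $\mathcal S(DM)$, which is spanned by the empty link. $\square$

For the product $M=S\times[0,1]$ with $\gamma=\partial S\times\{\tfrac12\}$, cut along the doubles of the discs $\text{arc}\times[0,1]$. Each cut contributes $\Delta_1^{-1}$ and each remaining circle contributes $\Delta_1$. Thus, as in [CM, Example 1.11],
$$\langle\gamma\rangle_{DM}=\Delta_1^{\chi(S)}=u^{-\chi(S)}(1+O(A^4)).\tag{5}$$

## 5. Normal surfaces in an isotopy class

In this section we fix an isotopy class $\sigma$, rel boundary, of minimal surfaces. Its members are incompressible, since compressing and discarding closed components would raise $\chi$.

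### 5.1. Conventions

Since $H_2(Y;\mathbb Z/2)=0$, every spanning surface $F$ cuts off a region $V(F)$ with $V(F)\cap\partial Y=R_+$. In particular $F$ is two-sided.

Surfaces are transverse to $\Gamma$. A *$\Gamma$-isotopy* is an isotopy rel boundary through such surfaces, and we identify $\Gamma$-isotopic surfaces. For $F,F'\in\sigma$, write $F\le F'$ if $V(F)\subset V(F')$ after $\Gamma$-isotopies. This relation is transitive. We make nested surfaces disjoint by sliding their boundaries to parallel copies of $\gamma$.

Choose positive reals $\lambda_e$ that are linearly independent over $\mathbb Q$, and define the *length* of a surface by
$$\ell(F)=\sum_e\lambda_e\,|F\cap e|.$$
Distinct spinal surfaces have distinct lengths.

We use the following standard consequences of Waldhausen's results [Wa, Proposition 3.1, Corollary 3.2, Proposition 5.4].

- **(W1)** If $F,G\in\sigma$ have disjoint interiors, then corresponding components cobound product regions.
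- **(W2)** Suppose that the interiors of $F,G\in\sigma$ intersect transversally in a nonempty set of curves, none of which bounds a disc in $F$ or $G$. Then there are subsurfaces $F_0\subset F$ and $G_0\subset G$ with $\partial F_0=\partial G_0\not\subset\gamma$, which cobound a product region whose interior misses $F\cup G$.
- **(W3)** An incompressible surface in $S\times[0,1]$, with boundary $\partial S\times\{\frac12\}$ and no closed components, is isotopic to $S\times\{\frac12\}$.

Let $D\subset Y\setminus\Gamma$ be a disc with $D\cap F=\partial D$, where $F\in\sigma$. Then $\partial D$ bounds a disc $D'\subset F$, and $D\cup D'$ bounds a ball whose interior misses $F$. We call $D$ a *reducing disc* if $D'$ meets $\Gamma$. In that case, replacing $D'$ by $D$ gives a shorter member of $\sigma$.

### 5.2. Normalization

The first lemma is a form of the barrier argument of Jaco–Rubinstein [JR].

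**Lemma 5.1.** *Let $F\in\sigma$.*

*(a) If $F$ is normal, then $F\setminus\Gamma$ is $\pi_1$-injective in $Y\setminus\Gamma$. In particular $F$ has no reducing disc.*

*(b) Let $W$ be a spinal surface disjoint from $F$, without closed components and with at most one long disc in each tetrahedron. If $F$ has no reducing disc disjoint from $W$, then $F$ is $\Gamma$-isotopic in $Y\setminus W$ to a normal surface.*

*Proof.* (a) The spaces $F\setminus\Gamma$ and $Y\setminus\Gamma$ deformation retract onto their dual graphs. The map between these graphs is an immersion, because a triangle or a quadrilateral meets each face of its tetrahedron at most once.

(b) By assumption, $F\setminus\Gamma$ is incompressible in the irreducible manifold $Y\setminus(\Gamma\cup W)$. The usual innermost disc argument makes $F$ meet the faces in arcs and the tetrahedra in discs.

A bigon between $F$ and an edge segment cannot lie on a boundary edge, since $\gamma$ meets that edge at most once. If such a bigon misses $W$, then the frontier of its neighborhood is a reducing disc missing $W$. So there are no such bigons.

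An innermost non-normal arc of $F$ in a face would give one, because $W$ has only normal arcs. Hence $F$ is spinal.

If $F$ had a long disc in some tetrahedron, then the long discs of $F\cup W$ there would form a parallel stack. At most one of them belongs to $W$. So some end of the stack belongs to $F$, and the bigon on its outer side misses $W$. This is a contradiction. $\square$

In particular, a shortest member of $\sigma$ in $Y\setminus W$ is normal after a $\Gamma$-isotopy in $Y\setminus W$.

Let $\mathcal N$ be the set of normal surfaces in $\sigma$. It is nonempty by the last remark, applied with $W=\emptyset$. The tight surfaces in $\sigma$ all have $d=x(Y,\gamma)$. There are finitely many of them because $Z(Y,\gamma)$ converges, and so $\mathcal N$ is finite.

**Lemma 5.2.** *The relation $\le$ is a partial order on $\mathcal N$.*

*Proof.* Suppose that $G\le G'\le G$. By Lemma 5.1, we can realize this by three disjoint nested normal surfaces. The union of the outer two has twice the weight of $G$, so it consists of two normally parallel copies of $G$. The surface $G'$ lies between them and has boundary $\gamma$. It is therefore normally parallel to $G$. $\square$

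**Lemma 5.3.** *For each tight $F\in\sigma$, there is a greatest $F^-\in\mathcal N$ with $F^-\le F$, and a least $F^+\in\mathcal N$ with $F\le F^+$.*

*Proof.* By symmetry it suffices to construct $F^-$. Put $F_0=F$. As long as $F_{i-1}$ has a reducing disc $D_i\subset V(F_{i-1})$, use it to remove a ball $C_i$ from $V(F_{i-1})$, and call the new surface $F_i$. The length decreases, so the process ends at some $F^-\le F$. This surface has no reducing disc in $V(F^-)$.

Let $W$ be a copy of $F$ pushed slightly out of $V(F)$, and let $C$ be the region between $F^-$ and $W$. It consists of a collar of $F$ and the balls $C_i$. Collapse the collar, and then retract each $C_i$ in turn onto the disc $D_i$, which misses $\Gamma$. This gives a retraction of $C\setminus\Gamma$ onto $F^-\setminus\Gamma$. Consequently $F^-$ has no reducing disc in $C$ either. By Lemma 5.1(b), $F^-$ is normal.

Now let $G\in\mathcal N$ satisfy $G\le F_{i-1}$. By Lemma 5.1(a) and an innermost circle argument, a $\Gamma$-isotopy in $V(F_{i-1})$ makes $G$ disjoint from $D_i$. Every component of $G$ reaches $\partial Y$, so $G$ misses $C_i$. Thus $G\le F_i$. By induction, $G\le F$ implies $G\le F^-$. $\square$

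### 5.3. The Euler characteristic

An *interval* of $\mathcal N$ is a set $I=\{G: G_-\le G\le G_+\}$ with $G_\pm\in\mathcal N$, where either bound, or both, may be omitted.

**Lemma 5.4.** *If $F$ is not the shortest element of an interval $I$, then $I$ contains a shorter element that is comparable with $F$.*

*Proof.* Let $U$ be the region between the bounding surfaces, which are pushed slightly outward. It suffices to find a member of $\sigma$ in $U$ that is shorter than $F$ and lies on one side of $F$. A shortest surface on that side is then normal by Lemma 5.1(b).

Among the shortest members of $\sigma$ in $U$, choose one, $G$, whose interior is transverse to $F$ and meets it in the fewest curves. Then $\ell(G)<\ell(F)$. The balls and product regions used below lie in $U$, since every component of a bounding surface reaches $\partial Y\setminus\gamma$.

*Case 1: the interiors are disjoint.* Some component of $G$ is shorter than the corresponding component of $F$. Exchange the two, using (W1).

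*Case 2: some intersection curve bounds a disc.* By incompressibility, such a curve bounds a disc in both surfaces. Among the discs in $F$ bounded by intersection curves, take an innermost one $E$ of least length. Let $E'\subset G$ be the disc with the same boundary.

Replacing $E'$ by $E$ in $G$ reduces the number of intersection curves. By the choice of $G$, we have $\ell(E')<\ell(E)$. An innermost disc $E''\subset E'$ is therefore shorter than the disc in $F$ with the same boundary. Replace that disc by $E''$.

*Case 3: otherwise.* Take $F_0$ and $G_0$ as in (W2). Replacing $G_0$ by $F_0$ in $G$ reduces the number of intersection curves, so $\ell(G_0)<\ell(F_0)$. Replace $F_0$ by $G_0$ in $F$.

In each case the new surface is shorter than $F$. It is obtained by pushing $F$ across a region whose interior misses $F$, so it lies on one side of $F$. $\square$

**Proposition 5.5.** *The order complex of $\mathcal N$ has Euler characteristic $1$.*

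*Proof.* For an interval $I$ and $t\in\mathbb R\cup\{\infty\}$, let $I_{<t}$ be the set of elements of $I$ of length less than $t$. We prove by induction on its cardinality that $I_{<t}$ is empty or has Euler characteristic $1$.

Suppose that $I_{<t}$ has at least two elements, and let $F$ be the longest one. The link of $F$ is the join of the order complexes of
$$\{G\in I:G\le F\}_{<\ell(F)}\qquad\text{and}\qquad\{G\in I:G\ge F\}_{<\ell(F)}.$$
Both are smaller sets of the same form, and one of them is nonempty by Lemma 5.4. So the link has reduced Euler characteristic $0$. Deleting $F$ therefore leaves the Euler characteristic unchanged, and the remaining set is $I_{<\ell(F)}$. $\square$

## 6. The lowest order term

### 6.1. The signed count

We keep the notation of Section 5.

**Lemma 6.1.** *If $G_-\le G_+$ in $\mathcal N$, then $\sum\epsilon(F)=1$, where the sum is over the tight $F\in\sigma$ with $G_-\le F\le G_+$.*

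*Proof.* By Lemma 5.1, we may take $G_\pm$ to be disjoint and normal. By (W1), the region $P$ between them is homeomorphic to $G_-\times[0,1]$, which is a union of handlebodies. Write $x=x(Y,\gamma)=-\chi(G_-)$. Proposition 4.2, together with (4) and (5), gives
$$Z(P,\gamma)=u^x+\text{terms of higher order}.$$

On the other hand, (2) and efficiency show that every weight in $Z(P,\gamma)$ has $d(n)\ge x$. Equality holds exactly when $F_n$ is tight and minimal, and such a surface belongs to $\sigma$ by (W3).

Conversely, let $F\in\sigma$ be tight with $G_-\le F\le G_+$. By Lemma 5.1 we can normalize $G_-$ and $G_+$ on the two sides of $F$, so $F$ comes from a weight on $P$. By Lemma 3.1, the coefficient of $u^x$ is the stated sum. $\square$

**Proposition 6.2.** *The signs of all the tight surfaces in $\sigma$ add up to $1$.*

*Proof.* For $G\le G'$ in $\mathcal N$, let $\mu(G,G')$ be the sum of $\epsilon(F)$ over the tight $F\in\sigma$ with $F^-=G$ and $F^+=G'$. Lemmas 5.3 and 6.1 say that
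$$\sum_{G_-\le G\le G'\le G_+}\mu(G,G')=1\qquad\text{whenever }G_-\le G_+ .$$
In the incidence algebra of $\mathcal N$ this reads $\zeta\mu\zeta=\zeta$. Hence $\mu=\zeta^{-1}$ is the Möbius function.

By Hall's formula, $\sum_{G\le G'}\mu(G,G')$ is the alternating count of the chains in $\mathcal N$. This count is $1$ by Proposition 5.5. $\square$

### 6.2. Proofs of the main results

*Proof of Theorem 1.2.* Existence and convergence are Propositions 2.1 and 4.1. By (2) and efficiency, every weight in $Z(Y,\gamma)$ has $d(n)\ge x(Y,\gamma)$, with equality exactly when $F_n$ is tight and minimal.

There are finitely many such weights. Each isotopy class of minimal surfaces contains one, so $N(Y,\gamma)$ is finite. By Lemma 3.1 and Proposition 6.2, each class contributes exactly $u^{x(Y,\gamma)}$ at the lowest order. $\square$

*Proof of Theorem 1.1.* Combine Theorem 1.2 with Proposition 4.2 and (4). $\square$

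*Proof of Corollary 1.3.* Under our assumptions, $(Y,\gamma)$ is taut exactly when $R_+$ and $R_-$, pushed into $Y$, are minimal. Indeed, either condition makes $R_\pm$ incompressible. Then, unless $Y$ is a ball with one suture, no suture bounds a disc in $Y$, and the Thurston norm of a spanning surface is $-\chi$. This proves (a).

If $(Y,\gamma)$ is taut and $N=1$, then $R_+$ and $R_-$ are isotopic rel boundary, so $Y$ is a product by (W1). The converse follows from (W3). This proves (b). $\square$

*Proof of Corollary 1.4.* For (a), recall that $S$ has minimal genus if and only if $Y$ is taut [Ga], and that $S$ is a fiber if and only if $Y$ is a product. Now apply Theorem 1.1, Corollary 1.3 and (5).

For (b), we first check that $Y_m$ satisfies (1). It is irreducible and $\pi_1$-injective in the infinite cyclic cover. The fundamental group of that cover contains no $\mathbb Z^2$, because $K$ is hyperbolic. Moreover, $Y_m$ has connected boundary and embeds in a $2^k$-fold cyclic branched cover of $K$, which is a mod 2 homology sphere. Hence $H_2(Y_m;\mathbb Z/2)=0$.

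A spanning surface in $Y_m$ projects to a singular Seifert surface, so its genus is at least $g(K)$ by [Ga, Section 6]. For large $m$, the manifold $Y_m$ contains a lift of a Seifert surface of minimal genus. Thus $x(Y_m,K)=2g(K)-1$, and Theorem 1.2 applies. $\square$

### 6.3. Example: the solid torus

Let $\gamma$ consist of two parallel essential curves on a solid torus, each winding $p$ times around the core. The product-to-sum formula [FG] gives
$$\langle\gamma\rangle=\begin{cases}\Delta_1^2=u^{-2}+\cdots,&p=0,\\ 1,&p=1,\\ 2,&p\ge2.\end{cases}$$
For $p=0$ the minimal surface is a pair of meridian discs, and the manifold is not taut. For $p=1$ it is a product. For $p\ge2$ it is taut, and the two minimal surfaces are the annuli $R_+$ and $R_-$.

## Appendix A. Proof of Proposition 4.1

The difficulty is that each crossing of $L$ with $B_e$ can lower the order of a term by about $n_e$. We show that this loss is paid for by $\delta$.

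### A.1. Reduction to graphs on $\partial H$

After resolving crossings, we may assume that $L$ is a multicurve on $\partial H$, transverse to $B$ and pushed into one half of $DH$.

We use the fusion rules of [KL]. A strand colored $1$ that runs parallel to a strand colored $k$ equals a sum over $\varepsilon=\pm1$ of graphs with a middle edge colored $k+\varepsilon$. The coefficients are $\Delta_{k+\varepsilon}/\theta(k,1,k+\varepsilon)$, and their orders are bounded.

A crossing has a similar expansion, with an extra factor $A^{\mp k}$ for $\varepsilon=1$ and $-A^{\pm(k+2)}$ for $\varepsilon=-1$. We expand every crossing $c$ of $L$ with a curve $B_{e(c)}$ in the same way: travelling along $B$, we meet the left branch of $L$ first and the right branch second.

In this way, $\langle L\cup B^{(n)}\rangle$ becomes a combination of boundedly many brackets $\langle s\rangle$. Here $s$ is a coloring of a fixed trivalent graph on $\partial H$ containing $B$, and $s-n$ is one of finitely many patterns. The coefficient of $\langle s\rangle$ has order at least $-|\tau|-O(1)$, where
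$$\tau=\sum_c\varepsilon_c\,n_{e(c)} .$$

We must also compare $L$ with a handle slide $L'$ over $B_e$. We may assume that the slide takes place along a short arc of $B_e$, free of crossings, to which a strand of $L$ is parallel.

Join that strand to $B_e$ at the two ends of the short arc, and delete the part of the strand between them. Let $X(k,j)$ be the resulting graph, with the long arc of $B_e$ colored $k$ and the short arc colored $j=k\pm1$. Following Lickorish [Li], fuse $L$ along the short arc and $L'$ along the long arc. Both $Z(L)$ and $Z(L')$ become the sum, over $k$, $j$ and the other colors, of
$$\frac{\Delta_k\Delta_j}{\theta(k,1,j)}\prod_{e'\ne e}\Delta_{n_{e'}}\,\langle X(k,j)\rangle .$$
Expanding the crossings in $X(k,j)$ gives colorings $s$ as before, with two additional vertices on the same side of $B_e$.

The kernel of $\mathcal S(H)\to\mathcal S(M)$ is spanned by handle slides [Pr1]. So both convergence and invariance follow from the next lemma, in which $|n|=\sum_e n_e$.

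**Lemma A.1.** *For each fixed pattern, $\operatorname{ord}\big(\Delta(n)\langle s\rangle\big)-|\tau|\to\infty$ as $|n|\to\infty$.*

### A.2. Proof of Lemma A.1

*Step 1: an auxiliary state sum.* Triangulate $\partial H$ so that our graph lies in the dual 1-skeleton, and so that the boundaries of the cutting discs are subcomplexes. Then $s$ is a weight on $\partial H$. Triangulate the cutting discs without new vertices. Cone each ball from an interior point, and mark one cone edge in each ball.

Cut $DH$ along the doubled discs, and evaluate the resulting planar graphs by the Kirillov–Reshetikhin formula [KR; KL]. This gives
$$\langle s\rangle=\sum_m z(m),$$
where $z$ is defined by (3), and $m$ runs over the weights that extend $s$ and vanish on the marked edges. By the triangle inequalities, the sum is finite and $m=O(|n|)$.

Suppose that the lemma fails. By Lemma 3.1, there is a sequence of pairs $(n,m)$ with $k=|n|\to\infty$ along which
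$$-2k-2\chi(m)+2\delta(m)-|\tau|\tag{6}$$
is bounded above. Pass to a subsequence with $m/k\to g$ and $n/k\to h$, so that $|h|=1$. The real weight $g$ equals $h_e$ on the boundary edges crossed by $B_e$, and vanishes on the other boundary edges.

The function $\delta$ is continuous and homogeneous of degree two, and the other terms in (6) are $O(k)$. Hence $\delta(g)=0$.

*Step 2: $-\chi(g)>1$.* Consider the real normal weights that have the quadrilateral types of $g$, vanish on the marked edges, and have boundary values of the form just described. They form a rational polyhedral cone on which $\chi$ is linear. It therefore suffices to prove $\chi(G)+|h|<0$ for a nonempty normal surface $G\subset H$ in this cone, whose boundary consists of $h_e$ copies of each $B_e$.

No component of $G$ lies inside a ball, since it would be a link of the cone point and would cross the marked edge. In particular $h\neq0$.

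A normal arc in a polygon triangulated without interior vertices cannot return to the side where it starts. So $G$ meets the cutting discs in the same arcs as the closed spinal surface $F_h\subset M$. In the balls, $F_h$ has discs with the same boundary curves as the pieces of $G$. Therefore
$$\chi(G)+|h|\le\chi(F_h)<0,$$
by efficiency.

*Step 3: $2\delta(m)\ge|\tau|-o(k)$.* For an oriented triangle with cyclically ordered sides $1,2,3$, define
$$\omega(m,g)=\sum_{i\in\mathbb Z/3}(m_ig_{i+1}-m_{i+1}g_i).$$
Let $\Omega_T$ be the sum of $\omega$ over the four faces of a tetrahedron $T$. A direct check shows that the normal triangles lie in the kernel of $\Omega_T$, and that the quadrilaterals satisfy $\Omega_T(Q_1,Q_2)=-\Omega_T(Q_1,Q_3)=\pm4$.

Suppose that $g$ has $y$ quadrilaterals of type $Q_1$ in $T$, and that $m$ has quadrilateral numbers $p_1,p_2,p_3$. Then
$$\Omega_T(m,g)=\pm4y(p_2-p_3).$$
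If $y>0$, then $p_1=(y+o(1))k$ and one of $p_2,p_3$ vanishes, so $\delta_T=p_1|p_2-p_3|$. If $y=0$, then $\Omega_T=0$. In both cases,
$$\delta_T\ge(1-o(1))\,\tfrac k4\,|\Omega_T(m,g)|.\tag{7}$$

In the sum $\sum_T\Omega_T(m,g)$, the interior faces cancel. A boundary triangle contributes only if some $B_e$ passes through it. Its contribution is then $\pm h_e$ times the jump of $s$ along $B_e$, where the sign is determined by the side of $B_e$ on which the third edge lies.

The two vertices produced by a crossing $c$ have opposite jumps and lie on opposite sides. Together they contribute $\pm2\varepsilon_ch_{e(c)}$, with the same overall sign for every $c$. The two additional vertices of $X(k,j)$ have opposite jumps and lie on the same side, so they cancel. Thus
$$\Big|\sum_T\Omega_T(m,g)\Big|=2\Big|\sum_c\varepsilon_ch_{e(c)}\Big|=\frac{2|\tau|}{k}+o(1).$$
Summing (7) over $T$ proves the claim.

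By Step 3, the expression (6) is at least $2k(-\chi(g)-1)-o(k)$. By Step 2, this tends to infinity, which is a contradiction.

Only $|\tau|$ entered the argument, so it applies to links in either half of $DH$. This proves Lemma A.1 and Proposition 4.1. $\square$
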